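# A Proof of the Continuous Spectrum of the Staggered Temperley–Lieb Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** The staggered Temperley–Lieb model describes the critical antiferromagnetic Potts model. Ikhlef, Jacobsen and Saleur predicted that its conformal spectrum is continuous, with the density of states of the $SL(2,\mathbb R)/U(1)$ black hole. For every loop weight $0<\beta<2$, we construct the eigenvalues that make up the predicted continuum of primary states. We prove their quantization condition, including the Gamma functions of the reflection amplitude, and their energies, with errors that decay as a power of the size. The result holds on the cylinder and in the link modules of the strip. We do not prove that these are the lowest eigenvalues.

## 1 Introduction

The selection rules proved in [1] list the eigenvalues of critical dense polymers, and confirm the discrete conformal spectrum found in [2]. Their proof uses free fermions. This paper treats an interacting model, built from the same generators and link states, whose conformal spectrum is expected to be continuous. We construct this continuum on the lattice and compute its density.

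The model is the loop model of [3] with alternating spectral parameters. It is equivalent to the Potts model on its antiferromagnetic critical line [4]. Jacobsen and Saleur [5], and then Ikhlef, Jacobsen and Saleur [6], found a number of low levels that grows with the width $N$. In [7], these levels were identified with the continuous series of the black hole theory of [8]. The evidence was a density of states with two parts, a term in $\log N$ and the derivative of a reflection phase.

This prediction was tested in [9, 10]. Bazhanov, Kotousov, Koval and Lukyanov [11, 12] gave it a precise form, by proposing a differential equation for the scaling limit of the Bethe roots. The strip was studied in [13, 14]. These works combine numerical solutions with formal asymptotic analysis.

The rigorous results that we know of concern the homogeneous model. Kozlowski [15] constructed its real Bethe states and their large-size expansions, and the six-vertex height function is known to converge to the free field [16]. The staggered model has an additional difficulty. The Fourier symbol of its linearized Bethe equations has a double zero, so the linear operator has no bounded inverse. This zero is also what produces the continuum. To our knowledge, theorem 2.1 is the first rigorous derivation of a black hole density of states from a lattice Hamiltonian.

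The proof rests on an order relation. The Bethe roots lie on two half-lines, and the equations are monotone if the two are ordered in opposite directions. We use the differential equation of [11] to build two trial configurations that satisfy strict inequalities of opposite signs. An exact solution is then trapped between them.

Several ingredients have precedents. The functional relation for the differential equation is of the type used by Dorey and Tateo [17]. Avila [18] used monotonicity for the quantization equations of anharmonic oscillators. Our computation of the energy is a real-variable version of the dilogarithm argument of [19].

The paper is organized as follows. Section 2 defines the model and states the result. Section 3 writes the Bethe equations in monotone form. Section 4 solves their scaling limit with the differential equation, and two technical steps are left to appendices A and B. Section 5 constructs the roots at finite size, and section 6 computes the energies.

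## 2 The staggered model and its spectrum

### 2.1 The Hamiltonian

Throughout, $N$ is even, $0<\gamma<\pi/2$, and
$$q=e^{i\gamma},\qquad \beta=2\cos\gamma,\qquad k=\frac\pi\gamma,\qquad \kappa=\frac k{k-2}=\frac{\pi}{\pi-2\gamma}>1 .$$
The Temperley–Lieb generators satisfy $U_i^2=\beta U_i$ and $U_iU_{i\pm1}U_i=U_i$, and commute when they are not adjacent. The Hamiltonian is
$$H=\beta\sum_iU_i-\sum_i\big(U_iU_{i+1}+U_{i+1}U_i\big).\tag{1}$$

On the **strip**, the generators are $U_1,\dots,U_{N-1}$, and $H$ acts on the module $V_N^d$ of link states with $d$ defects.

On the **cylinder**, indices are taken modulo $N$ and $H$ acts on $(\mathbb C^2)^{\otimes N}$. The generator $U_i$ kills parallel spins at sites $i,i+1$, and acts on $\uparrow\downarrow,\downarrow\uparrow$ by $\left(\begin{smallmatrix}q&-1\\-1&q^{-1}\end{smallmatrix}\right)$. In $U_N$, the off-diagonal entries carry a twist $e^{\pm2i\varphi}$, with $\varphi$ real. We fix the sector $S^z=S\ge0$.

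The two geometries are treated together, with the following parameters.

| | $b$ | $L$ | $p$ | $\bar p$ | allowed integers $m$ |
|---|---|---|---|---|---|
| cylinder | $0$ | $N/2$ | $\frac12(S+\varphi/\gamma)$ | $\frac12(S-\varphi/\gamma)$ | $m\equiv N/2-S \pmod 2$ |
| strip | $1$ | $N$ | $\frac12(d+1-k)$ | $p$ | $m\equiv N-d\pmod 4$ |

We also set $\alpha=2p/k$ and $\bar\alpha=2\bar p/k$.

### 2.2 The transfer matrix

The transfer matrix is built from the face operators $\sin(\gamma-u)+\sin u\,U_i$, with inhomogeneities alternating between $\pm\pi/4$. It has one row on the cylinder and two on the strip. Up to a scalar factor, it is a commuting family $\Lambda(z)$, polynomial in $z=qe^{-2iu}$. Baxter's equation reads
$$\Lambda(z)Q(z)=e^{i\pi\alpha}\phi(q^{-1}z)Q(q^2z)+e^{-i\pi\alpha}\phi(qz)Q(q^{-2}z),\qquad \phi(z)=(1-z^2)^b(1+z^2)^L.\tag{2}$$
Here $Q$ is a polynomial with $Q(0)=1$. On the cylinder it has degree $N/2-S$. On the strip it has degree $N-d$, and its zeros come in pairs $z,1/z$ different from $\pm1$. We only consider polynomials with real simple zeros, and we use three known facts.

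**(a)** If the right side of (2) vanishes at the zeros of $Q$, the algebraic Bethe ansatz [20, 21] gives a vector with $S^z=S$ on the cylinder, and $S^z=d/2$ on the strip. It is either zero or an eigenvector, with the eigenvalue defined by (2).

**(b)** This vector is non-zero if the Jacobian of the logarithmic Bethe equations is non-zero. This follows from the norm formulas of [20] on the cylinder and [22] on the strip.

Both facts hold for arbitrary inhomogeneities, with the factor $(1+z^2)^L$ changed accordingly.

**(c)** Let $\mathsf t(z)=\Lambda(z)/\phi(qz)$. The matrices $\mathsf t(\pm iq)$ are invertible, and [6, 12, 13, 14]
$$H=-2^{-b}\,i\sin2\gamma\sum_{z=\pm iq}z\,\mathsf t(z)^{-1}\mathsf t'(z).$$

The *quasi-shift* is $B=\mathsf t(iq)\,\mathsf t(-iq)^{-1}$. Write the zeros of $Q$ as $\sigma e^x$, with $\sigma=\pm$. By (2), the eigenvalues of $H$ and $B$ are
$$E=-2^{-b}\sum_{\text{zeros}}e(x),\qquad e(x)=\frac{2\sin^22\gamma}{\cosh2x+\cos2\gamma},\qquad \mathsf B=\prod_{\text{zeros}}\frac{\cosh x-\sigma\sin\gamma}{\cosh x+\sigma\sin\gamma}.\tag{3}$$

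### 2.3 The main result

Let $I=\int_0^1\sqrt{1-t^{k-2}}\,dt$ and $v=\kappa\sin2\gamma$. Define
$$\Delta_p(s)=s\log\frac{2^\kappa L}{I}-\arg\Gamma\big(\tfrac12+p+is\big),\qquad h(p,s)=\frac{p^2}k+\frac{s^2}{k-2}-\frac1{12},$$
$$e_\infty=-\frac\kappa{2\pi}\int\frac{e(x)}{\cosh\kappa x}\,dx .$$
The argument of $\Gamma$ is continuous in $s$ and vanishes at $s=0$. The number $h(p,s)$ is the conformal weight $\frac{p^2}k+\frac{s^2+1/4}{k-2}$ of the black hole theory, minus one twenty-fourth of its central charge $2+\frac6{k-2}$.

**Theorem 2.1.** *Fix $\gamma$, a sector with $p,\bar p>-\frac12$, and $s_0>0$. There is $c>0$ such that the following holds for large $N$. Let $m$ be an allowed integer, and let $s\in[-s_0,s_0]$ solve*
$$\Delta_p(s)+\Delta_{\bar p}(s)=\frac{\pi m}2.\tag{4}$$
*Then $H$ and $B$ have a common eigenvector in this sector, with*
$$\log\mathsf B=\frac{4\pi s}{k-2}+O(N^{-c}),$$
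$$E=\begin{cases}Ne_\infty+\dfrac{4\pi v}N\big(h(p,s)+h(\bar p,s)\big)+O(N^{-1-c})&\text{on the cylinder,}\\[2mm] Ne_\infty+e_{\rm b}+\dfrac{2\pi v}N\,h(p,s)+O(N^{-1-c})&\text{on the strip.}\end{cases}$$
*The errors are uniform in $m$. The constant $e_{\rm b}$ depends only on $\gamma$ and is given in section 6.*

The hypothesis is $|\varphi|<(S+1)\gamma$ on the cylinder, which includes the untwisted sector $S=0$. On the strip it is $d>k-2$. Its boundary is the first pole of the Gamma function.

Consecutive solutions of (4) are at distance of order $1/\log N$, which is much larger than the errors. Different values of $m$ therefore give different eigenvalues of $B$, and we obtain the following.

**Corollary 2.2.** *The eigenvectors of theorem 2.1 are linearly independent. Their density in $s$, that is, the derivative with respect to $s$ of their label in (4), is*
$$\frac1{2^b\pi}\left[2\log\frac{2^\kappa L}I-\operatorname{Re}\frac{\Gamma'}{\Gamma}\big(\tfrac12+p+is\big)-\operatorname{Re}\frac{\Gamma'}{\Gamma}\big(\tfrac12+\bar p+is\big)\right].$$
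*In particular, the rescaled eigenvalues of $H$ fill a half-line as $N\to\infty$. Every interval of that half-line contains at least a constant times $\log N$ of them.*

Here the label counts the allowed values of $m$, so it is $m/2^{b+1}$ up to a constant. This is the density predicted for the primary states in [7, 11, 14].

In the proofs, $c$ and $C$ are positive constants, independent of $N$ and $m$, whose values may change from line to line.

## 3 The Bethe equations

### 3.1 Counting functions

We label the roots of sign $\sigma$ by half-integers, as $x_j^\sigma$ with $j=\frac12,\frac32,\dots,M_\sigma-\frac12$. On the strip, we add to this list one fictitious root $x=0$ of each sign. Let $\nu_\sigma(x)$ be the number of roots of sign $\sigma$ that are at most $x$.

Introduce the kernels
$$a_0(x)=\frac1{2\pi}\frac{\sin2\gamma}{\cosh x-\cos2\gamma},\qquad a_1(x)=\frac1{2\pi}\frac{\sin2\gamma}{\cosh x+\cos2\gamma},$$
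and let $K_0=a_0-a_1$ and $K_1=a_0+a_1$. For a pair of functions $u=(u_+,u_-)$, set
$$(Pu)_\sigma=a_0*u_\sigma-a_1*u_{-\sigma}.$$
Both $a_0$ and $a_1$ are positive and comparable to $e^{-|x|}$, and their derivatives are $O(e^{-|x|})$. The Fourier transforms are
$$\hat K_0=\frac{\sinh(\frac\pi2-2\gamma)\omega}{\sinh\frac\pi2\omega},\qquad \hat K_1=\frac{\cosh(\frac\pi2-2\gamma)\omega}{\cosh\frac\pi2\omega},$$
so that
$$\int K_0=1-\frac4k,\qquad\int K_1=1,\qquad\int x^2K_1=2\gamma(\pi-2\gamma).\tag{5}$$

**Definition 3.1.** We write $u\preceq u'$ if $\sigma u_\sigma\le\sigma u'_\sigma$ for both signs $\sigma$.

Because $a_0$ and $a_1$ are positive, $P$ preserves this order.

At $z=\sigma e^x$, the two terms on the right of (2) are complex conjugates. Taking the argument of each linear factor, we find that their sum is a non-zero multiple of $\cos\pi Z_\sigma(x)$, where
$$Z=f_0+bf_1-\alpha+P\nu,$$
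$$f_0=\frac L\pi\arg(1+q^2e^{2x}),\qquad f_1=\frac1\pi\arg(1-q^2e^{2x})-K_0*\mathbf 1_{[0,\infty)}.$$
The last term of $f_1$ cancels the fictitious roots. We will solve the Bethe equations in the form
$$Z_\sigma(x_j^\sigma)=j\qquad\text{for all } j \text{ and }\sigma.\tag{6}$$

### 3.2 The smooth background

Let $n_i$ be the bounded solution of $n_i=f_i+K_0*n_i$ that vanishes at $-\infty$, and let $n=n_0+bn_1$. The Fourier transform gives
$$n_0(x)=\frac L\pi\arctan e^{\kappa x},\qquad \widehat{n_1'}=-\frac{\sinh(\frac\pi2-\gamma)\omega+\sinh(\frac\pi2-2\gamma)\omega}{2\cosh(\frac\pi2-\gamma)\omega\,\sinh\gamma\omega}.$$
Hence $n_1(\infty)=(3-k)/2$. Moreover $n_1'$ is even, and it is $O(e^{-\kappa_1|x|})$ together with its derivatives, for any fixed $\kappa_1$ with $1<\kappa_1<\min(\kappa,k)$.

The density of roots is $\rho=n_0'=L\kappa/(2\pi\cosh\kappa x)$. It is of order one at the two *edges* $x=\pm X$, where $X=\kappa^{-1}\log(L/\pi)$. For $x\le0$,
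$$D(x):=\big|n(x)-e^{\kappa(x+X)}\big|\le C\big(Le^{3\kappa x}+e^{\kappa_1x}\big).\tag{7}$$

The counting function can now be written as
$$Z=n-\alpha+P(\nu-n).\tag{8}$$
We choose the numbers of roots to be
$$M_\sigma=n(\infty)-\frac{p+\bar p}2-\frac{\sigma m}2 .$$
For allowed $m$, these are integers and give the right degree for $Q$. On the strip they are odd.

The *reflection* sends $x_j^\sigma$ to $-x^\sigma_{M_\sigma-j}$. By (5), and since $n(x)+n(-x)=n(\infty)$, it exchanges $p$ with $\bar p$ and sends $Z_\sigma(x)$ to $M_\sigma-Z_\sigma(-x)$. On the strip, we need a solution of (6) that is invariant under the reflection. Its middle roots are then the fictitious ones.

### 3.3 Oscillating integrals

Let $\operatorname{saw}(t)$ be the nearest integer to $t$, minus $t$.

**Lemma 3.2.** *Let $F$ be a bounded function of period $1$ and mean zero. Suppose that $Y'\ge R>0$ and $|Y''|\le CY'$ on an interval. Then, on this interval,*
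$$\Big|\int g\,F(Y)\,dx\Big|\le\frac CR\Big(\sup|g|+\int\big(|g|+|g'|\big)\Big).$$

*Proof.* The function $F$ has a bounded primitive $\mathcal F$. Write the integrand as $(g/Y')\,\frac d{dx}\mathcal F(Y)$ and integrate by parts. ∎

## 4 The differential equation

Following [11], we consider
$$\psi''(y)=V\psi(y),\qquad V=p^2+e^{ky}+2s\lambda e^y-\lambda^2e^{2y}.\tag{9}$$
The parameters range over $k>2$, $p>-\frac12$ and $s\in\mathbb R$. All estimates in this section are uniform on compact sets of parameters.

Let $\psi$ be the solution
$$\psi=e^{py}\sum_{i,l\ge0}c_{il}\,(\lambda e^y)^ie^{kly},\qquad c_{00}=1.$$
The recursion for $c_{il}$ divides by $(i+kl)(i+kl+2p)$, which is positive. The series converges everywhere and is entire in $\lambda$. We call $\lambda$ an *eigenvalue* if $\psi$ decays as $y\to+\infty$.

### 4.1 The eigenvalues

Define the affine functions
$$\ell_\sigma(\theta)=-\frac p2-\frac\sigma\pi\Big(\kappa s\theta+s\log\frac{2^\kappa\pi}I-\arg\Gamma\big(\tfrac12+p+is\big)\Big).$$

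**Proposition 4.1.** *The eigenvalues are real and non-zero. They depend continuously on the parameters and increase with $s$. Label those of sign $\sigma$ by $j=\frac12,\frac32,\dots$, in order of increasing modulus, and define $\theta_j^\sigma$ by $e^{\kappa\theta_j^\sigma}=I|\lambda|^\kappa/\pi$. Then*
$$e^{\kappa\theta_j^\sigma}+\ell_\sigma(\theta_j^\sigma)=j+O(j^{-c}).\tag{10}$$

*Proof.* Let $\lambda$ be an eigenvalue and put $\tilde\psi=e^{-py}\psi$. Then
$$(e^{2py}\tilde\psi')'=e^{2py}(V-p^2)\tilde\psi .$$
Multiply by the conjugate of $\tilde\psi$ and integrate. The boundary term at $-\infty$ vanishes because $2p+1>0$. We obtain $\lambda^2J_2-2s\lambda J_1-J_0=0$, where
$$J_2=\int e^{2y}|\psi|^2,\qquad J_1=\int e^y|\psi|^2,\qquad J_0=\int e^{2py}\big(|\tilde\psi'|^2+e^{ky}|\tilde\psi|^2\big)$$
are positive. So $\lambda$ is real and non-zero, and
$$-\int\partial_\lambda V\,\psi^2=2\lambda J_2-2sJ_1=\frac{\lambda^2J_2+J_0}\lambda.\tag{11}$$

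For real $\lambda$, consider the difference between the Prüfer angles of $\psi$ and of the decaying solution. It equals $l\pi$ exactly when $\lambda$ is an eigenvalue whose eigenfunction has $l$ zeros. At $\lambda=0$ it lies in $(-\pi,0)$, since $\tilde\psi$ increases while the corresponding decaying solution decreases.

At an eigenvalue, the derivative of this difference is a positive multiple of (11). Multiples of $\pi$ are therefore crossed only upwards as $|\lambda|$ grows. It follows that the eigenfunction with label $j$ has $j-\frac12$ zeros, and that its eigenvalue is continuous in the parameters. First-order perturbation theory gives
$$\partial_s\lambda=\frac{2\lambda^2J_1}{\lambda^2J_2+J_0}>0 .$$
The asymptotic formula (10) is proved in appendix A. ∎

### 4.2 The Bethe equations at an edge

Let $\nu^{\rm e}_\sigma(\theta)$ count the $\theta_j^\sigma$ that are at most $\theta$. In analogy with (8), set
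$$w^{\rm e}=-\alpha+P(\nu^{\rm e}-e^{\kappa\theta}),\qquad Z^{\rm e}=e^{\kappa\theta}+w^{\rm e},\qquad\varepsilon=w^{\rm e}-\ell .$$

**Proposition 4.2.**

*(i) There is $c\in(0,1)$ such that $\varepsilon(\theta)=O(e^{-c\theta})$ on $\mathbb R$. The function $w^{\rm e}$ is bounded for $\theta\le0$, and its first two derivatives are bounded on $\mathbb R$. It is continuous in the parameters, and it decreases with $s$ for the order $\preceq$.*

*(ii) For all $j$ and $\sigma$, we have $Z^{\rm e}_\sigma(\theta_j^\sigma)=j$.*

*Proof.* (i) By (10), for large $\theta$,
$$\nu^{\rm e}_\sigma-e^{\kappa\theta}=\ell_\sigma+\operatorname{saw}(e^{\kappa\theta}+\ell_\sigma)+\delta_\sigma,\qquad\int_\theta^{\theta+1}|\delta_\sigma|=O(e^{-c\theta}).$$
By (5), $P\ell=\ell+\alpha$. To estimate $\varepsilon(\theta)$ for large $\theta$, split the convolution at $\theta/2$. The part to the left is $O(\theta e^{-\theta/2})$. The part to the right is $O(e^{-c\theta})$ by lemma 3.2.

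The function $u=\nu^{\rm e}-e^{\kappa\theta}$ is bounded for $\theta\le0$ and satisfies $|u(\theta)-u(\theta')|\le C(1+|\theta-\theta'|)$. Since the derivatives of the kernels have integral zero, this gives the remaining bounds. Continuity follows by dominated convergence. Finally, $\nu^{\rm e}$ decreases with $s$ for $\preceq$ by proposition 4.1, and $P$ preserves the order.

(ii) The symmetry $(\lambda,s)\mapsto(-\lambda,-s)$ lets us take $\sigma=+$. Suppose first that $\kappa$ is not an integer. Appendix B constructs a real entire function $A$ of order at most $\kappa$, with $A(0)>0$. Its zeros are the eigenvalues, they are simple, and at each of them
$$\operatorname{Re}\big(q^{2p}A(q^2\lambda)\big)=0.\tag{12}$$

In the upper half-plane, $-\frac1\pi\arg A$ is harmonic, with boundary values $\sigma\nu_\sigma^{\rm e}$ on the half-line of sign $\sigma$. By Hadamard's factorization, it is $O(|\lambda|^{\kappa+\epsilon})$ for every $\epsilon>0$. Subtract from it the Poisson integral of $\sigma(\nu^{\rm e}_\sigma-e^{\kappa\theta})$ and the harmonic function
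$$\frac I\pi|\lambda|^\kappa\,\frac{\sin\kappa(\frac\pi2-\arg\lambda)}{\sin\frac{\pi\kappa}2}.$$
The result is locally bounded, and vanishes on the real axis outside a discrete set. By Schwarz reflection, it is the imaginary part of a real polynomial of degree less than $\kappa$.

We evaluate this decomposition on the ray $\arg\lambda=2\gamma$. There the Poisson kernels of the two half-lines are $a_0$ and $a_1$. The displayed function equals $e^{\kappa\theta}$, because $\kappa(\pi-2\gamma)=\pi$. For $\lambda>0$, we obtain
$$-\frac1\pi\arg\big(q^{2p}A(q^2\lambda)\big)=Z_+^{\rm e}(\theta)+\Pi(\lambda),$$
where $\Pi$ is a real polynomial of degree less than $\kappa$ with $\Pi(0)=0$.

At the positive eigenvalues, the left side is a half-integer by (12). By (i) and (10), $Z^{\rm e}_+(\theta_j^+)=j+o(1)$. So the values of $\Pi$ at these eigenvalues approach the integers. Their successive differences tend to zero, since the spacing of the eigenvalues is $O(\lambda^{1-\kappa})$. These values are therefore bounded, and $\Pi=0$.

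We have shown that $Z^{\rm e}_+(\theta_j^+)-j$ is an integer when $\kappa\notin\mathbb Z$. It is continuous in $(k,p,s)$, so it is the same integer for all parameters. We evaluate it at $k=4$ and $s=0$. There $a_0=a_1$, $\nu_+^{\rm e}=\nu_-^{\rm e}$ and $I=\pi/4$, so that $Z^{\rm e}=\lambda^2/4-p/2$. Equation (9) becomes the radial harmonic oscillator, with eigenvalues $\lambda^2=4j+2p$. The integer is zero. ∎

## 5 The construction of the roots

### 5.1 Trial configurations

Fix $m$ and $s$ as in theorem 2.1. On $[-s_0-1,s_0+1]$, the derivatives of $\Delta_p$ and $\Delta_{\bar p}$ are $\log L+O(1)$. For $|t|\le1$ we can therefore define $s'$ and $\bar s'$ by
$$\Delta_p(s')=\Delta_p(s)+t,\qquad\Delta_{\bar p}(\bar s')=\Delta_{\bar p}(s)-t .$$
Both $s'-s$ and $s-\bar s'$ have the sign of $t$ and are comparable to $t/\log L$.

We use the edge solution with parameters $(p,s')$ on the left, and the one with parameters $(\bar p,\bar s')$ on the right. Bars denote the latter. Let $\zeta$ be a fixed smooth function, equal to $1$ for $x\le-1$ and to $0$ for $x\ge0$. Set
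$$Y^t_\sigma(x)=\begin{cases}n(x)+\ell_\sigma(X+x)+\zeta(x)\,\varepsilon_\sigma(X+x),&x\le0,\\ M_\sigma-n(-x)-\bar\ell_\sigma(X-x)-\zeta(-x)\,\bar\varepsilon_\sigma(X-x),&x\ge0.\end{cases}$$
By (4), the affine parts of $Y^t_\sigma-n$ on the two sides are
$$-\frac p2-\frac\sigma\pi\big(\kappa s'x+\Delta_p(s)+t\big)\qquad\text{and}\qquad-\frac p2-\frac\sigma\pi\big(\kappa\bar s'x+\Delta_p(s)+t\big).\tag{13}$$
So $Y^t$ is continuous, with a small corner at $x=0$. This corner will provide the strict inequalities.

We have $(Y^t_\sigma)'=\rho+O(1)$. Fix $\theta_0$ so large that $(Y^t_\sigma)'\ge\rho/2$ for $|x|\le X-\theta_0$, and that both edge functions satisfy $(Z^{\rm e}_\sigma)'\ge\frac\kappa2e^{\kappa\theta}$ for $\theta\ge\theta_0$. Then fix an integer $j_0$ such that $\theta_j^\sigma$ and $\bar\theta_j^\sigma$ exceed $\theta_0+1$ for $j>j_0$. Neither choice depends on $N$, $m$ or $t$.

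**Definition 5.1.** The *trial configuration* $x_j^\sigma(t)$ is defined as follows.

- For $j<j_0$, set $x_j^\sigma(t)=\theta_j^\sigma-X$ and $x^\sigma_{M_\sigma-j}(t)=X-\bar\theta_j^\sigma$.
- For $j_0<j<M_\sigma-j_0$, let $x_j^\sigma(t)$ be the solution of $Y_\sigma^t(x)=j$ with $|x|\le X-\theta_0$.

We write $\nu^t$ for its step function, and $Z^t$ for its counting function (8).

The difference $\nu^t-Y^t$ is bounded on $\mathbb R$, and equals $\operatorname{saw}(Y^t)$ for $|x|\le X/2$.

**Proposition 5.2.** *There is $c_0>0$ such that, for all real $x$,*
$$\sigma\big(Z_\sigma^t-Y^t_\sigma\big)(x)=\frac\kappa\pi(s'-\bar s')\int_0^\infty K_1(|x|+y)\,y\,dy+O\big(L^{-c_0}e^{-|x|}\big).\tag{14}$$
*Moreover, $Y_\sigma^t(x)=j+O(L^{-c_0}e^{-|x|})$ at $x=x_j^\sigma(t)$.*

*Proof.* By reflection, it suffices to take $x\le0$. The second claim is exact for $j>j_0$. For $j<j_0$, it follows from proposition 4.2(ii) and (7), because $x=-X+O(1)$ and $\kappa_1>1$.

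For the first claim, we evaluate the left edge functions at $X+x$ and put $W=Y^t-n$. Subtracting the definition of $w^{\rm e}$ from (8) gives
$$Z^t-Y^t=(w^{\rm e}-W)+P(W-w^{\rm e})+P\Xi,\qquad\Xi=(\nu^t-Y^t)-(\nu^{\rm e}-Z^{\rm e}).$$
In the convolutions, we bound the kernels and their derivatives at $x-y$ by $Ce^xe^{-y}$.

The function $W-w^{\rm e}$ vanishes for $y\le-1$ and is $O(e^{-cX})$ on $[-1,0]$. For $y>0$, equation (13) and proposition 4.2(i) give
$$W_\sigma-w^{\rm e}_\sigma=\frac{\sigma\kappa}\pi(s'-\bar s')\,y+O\big(e^{-c(X-y)}\big),\qquad c<1 .$$
So the first two terms give the main term of (14), with an error $O(e^{-cX}e^x)$.

It remains to bound $P\Xi$. We split the integral into three parts.

*The region $y\le-X/2$.* Here $|Y^t-Z^{\rm e}|=D$. The first $j_0$ roots of the two configurations coincide. The others are displaced by $O(D/\rho)$, and there are $O(\rho)$ of them per unit length. The integral of $|\Xi|$ over a unit interval is therefore bounded by a constant times the right side of (7). The contribution is at most
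$$Ce^x\int_{-\infty}^{-X/2}e^{-y}\big(Le^{3\kappa y}+e^{\kappa_1y}\big)\,dy\le Ce^x\Big(L^{-(1-1/\kappa)/2}+e^{-(\kappa_1-1)X/2}\Big).$$

*The region $|y|\le X/2$.* Here $\Xi=\operatorname{saw}(Y^t)-\operatorname{saw}(Z^{\rm e})$, and both arguments have derivative at least $cL^{1/2}$. We apply lemma 3.2 on each side of the origin. The contribution is at most
$$Ce^xe^{X/2}L^{-1/2}\le Ce^xL^{-(1-1/\kappa)/2}.$$

*The region $y\ge X/2$.* Here $\Xi$ is bounded, and the contribution is $O(e^xe^{-X/2})$.

Since $\kappa>1$ and $\kappa_1>1$, every error is $O(L^{-c_0}e^x)$ for some $c_0>0$. ∎

### 5.2 An exact solution

Decrease $c_0$ if necessary, so that $\varepsilon$ and $\bar\varepsilon$ are $O(L^{-c_0})$ for $\theta\ge X/2$. Set $\eta=L^{-c_0/2}$. The integral in (14) is comparable to $e^{-|x|}$, so the main term dominates when $t=\pm\eta$. For large $L$ and all $j,\sigma$, we obtain
$$\sigma\big(Z_\sigma^{\eta}(x_j^\sigma(\eta))-j\big)>0>\sigma\big(Z_\sigma^{-\eta}(x_j^\sigma(-\eta))-j\big).\tag{15}$$

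These two configurations are ordered. Indeed $Y^\eta\preceq Y^{-\eta}$ for $|x|\ge1$ by proposition 4.2(i), and for $|x|\le1$ by (13). Together with proposition 4.1, this gives
$$\sigma x_j^\sigma(-\eta)\le\sigma x_j^\sigma(\eta).$$
Let $\mathcal K$ be the box of configurations in which each $x_j^\sigma$ lies between $x_j^\sigma(-\eta)$ and $x_j^\sigma(\eta)$.

For a given sign $\sigma$, these intervals are disjoint and ordered by $j$. Near the edges, this follows from the continuity of the $\theta_j^\sigma$ in $s$. Elsewhere it follows from $\sup|Y^\eta-Y^{-\eta}|\to0$, which is a consequence of (13) and of the continuity and uniform decay of $\varepsilon$.

**Proposition 5.3.** *The box $\mathcal K$ contains a solution of (6) for which (2) defines an eigenvalue of $\Lambda(z)$ in the given sector.*

*Proof.* Put $F_j^\sigma=Z_\sigma(x_j^\sigma)-j$. Every configuration in $\mathcal K$ satisfies $\nu^\eta\preceq\nu\preceq\nu^{-\eta}$, and therefore
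$$Z^\eta\preceq Z\preceq Z^{-\eta}.\tag{16}$$
By (15), $F_j^\sigma$ is positive on the face of $\mathcal K$ where $x_j^\sigma$ is largest, and negative on the opposite face.

Consider the map that sends $\mathbf x$ to the point of $\mathcal K$ nearest to $\mathbf x-F(\mathbf x)$. It has a fixed point by Brouwer's theorem. The signs on the faces force this point to be interior, so it solves $F=0$.

On the strip, the reflection exchanges the two trial configurations. It therefore preserves $\mathcal K$ and commutes with our map. Applying Brouwer's theorem to the invariant configurations in $\mathcal K$ gives an invariant solution.

We must still show that a solution gives an eigenvalue. The signs on the faces are strict, so solutions in $\mathcal K$ persist under small changes of the equations. We replace $(1+z^2)^L$ by a nearby real polynomial with constant term $1$. On the strip, we take it to be $z^N$ times a monic polynomial in $z+1/z$, and we also move $\gamma$ slightly so that $\gamma/\pi$ is irrational.

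There are $N$ real parameters in both cases. The variation of the equation for a zero $z$ of $Q$ is $\frac1\pi\operatorname{Im}(\delta\phi/\phi)(qz)$. The points $q^{\pm1}z$ are non-real and impose at most $N$ distinct interpolation conditions. So the variations of the independent equations can be prescribed arbitrarily. By Sard's theorem, almost every such change makes all the solutions in $\mathcal K$ non-degenerate. Facts (a) and (b) then give an eigenvector.

On the strip, this eigenvector lies in the weight space $S^z=d/2$. For irrational $\gamma/\pi$, that space is the direct sum of the modules $V_N^{d'}$ with $d'\ge d$. The braid limit of the transfer matrix acts on $V_N^{d'}$ as $2\cos(d'+1)\gamma$, up to a common normalization [23]. Equation (2) at $z=0$ selects $d'=d$.

Finally, let the changes tend to zero. Along a subsequence, the solutions and the normalized eigenvectors converge. ∎

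The box also shows that, for fixed $j$, the difference $x_j^\sigma+X-\theta_j^\sigma(p,s)$ tends to zero. This is the correspondence between Bethe roots and eigenvalues of (9) that was proposed in [11].

## 6 The energies

Take the solution of proposition 5.3 and put
$$u=\nu-n,\qquad w=Z-n=-\alpha+Pu,\qquad\Sigma=\nu-Z,\qquad G_\sigma=\tfrac1{24}-\tfrac12\Sigma_\sigma^2 ,$$
$$\ell^*_\sigma(x)=-\frac p2-\frac\sigma\pi\big(\kappa sx+\Delta_p(s)\big).$$

**Lemma 6.1.** *The functions $\Sigma$, $w'$ and $w''$ are bounded, and $w=\ell^*+O(L^{-c})$ for $|x|\le X/2$. If $|g|+|g'|\le e^{-|x|}$ on one of the half-lines $\pm x>0$, then the integrals of*
$$g\,\Sigma_\sigma,\qquad g\,G_\sigma,\qquad g\,(u_\sigma-\ell_\sigma^*)$$
*over that half-line are $O(L^{-c})$.*

*Proof.* By (14) and (16), $Z$ lies between $Y^\eta$ and $Y^{-\eta}$, up to $O(\eta)$. With (13), this gives the estimate on $w$.

The functions $Y^{\pm\eta}-n$ are uniformly Lipschitz, and $\nu^{\pm\eta}-Y^{\pm\eta}$ are bounded. So $\Sigma$ is bounded, and $|u(x)-u(y)|\le C(1+|x-y|)$. The bounds on $w'$ and $w''$ follow.

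For $|x|\le X/2+1$ we now have $Z_\sigma'\ge cL^{1/2}$. Hence $\Sigma_\sigma=\operatorname{saw}(Z_\sigma)$ for $|x|\le X/2$. Both $\operatorname{saw}$ and $\frac1{24}-\frac12\operatorname{saw}^2$ have mean zero, so lemma 3.2 applies there. The region $|x|>X/2$ contributes $O(Xe^{-X/2})$. ∎

### 6.1 A sum rule

We have $e=\frac{2\pi\sin2\gamma}Lf_0'$ and $f_0'=\rho-K_0*\rho$. Also,
$$\Sigma_++\Sigma_-=2\alpha+(u_++u_-)-K_0*(u_++u_-).$$
Let $\tau(x)=-\tanh\kappa x$, so that $\rho'=\kappa\tau\rho$. An integration by parts gives the exact identity
$$-\sum_{j,\sigma}e(x_j^\sigma)=-2\int e\,dn+\frac{2\pi v}L\,\mathcal E,\qquad\mathcal E=\sum_\sigma\int\tau\rho\,\Sigma_\sigma\,dx.\tag{17}$$

**Proposition 6.2.** $\mathcal E=h(p,s)+h(\bar p,s)+O(L^{-c})$.

*Proof.* Substitute $\rho=Z_\sigma'-w_\sigma'-bn_1'$ in (17). The term with $n_1'$ is $O(L^{-c})$ by lemma 6.1.

*The term with $Z'$.* At each root, $\Sigma_\sigma$ jumps from $-\frac12$ to $\frac12$. So $G_\sigma$ is continuous, and $G_\sigma'=\Sigma_\sigma Z_\sigma'$. The limits of $\Sigma_\sigma$ at $-\infty$ and $+\infty$ are $\alpha$ and $-\bar\alpha$. We integrate by parts, and bound $\int\tau'G_\sigma$ by lemma 6.1. This gives
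$$\sum_\sigma\int\tau\,\Sigma_\sigma Z_\sigma'=-\frac16+\frac{4(p^2+\bar p^2)}{k^2}+O(L^{-c}).\tag{18}$$

*The term with $w'$.* By lemma 6.1, we may replace $\tau$ by $-\operatorname{sgn}x$. We first compute the integral over $x<0$. Put
$$u^0=\tfrac12(u_++u_-+p),\qquad u^1=\tfrac12(u_+-u_-),$$
and define $w^0$ and $w^1$ in the same way. Then $w^i=K_i*u^i$, and
$$\sum_\sigma\Sigma_\sigma w_\sigma'=2\sum_{i=0,1}(u^i-w^i)(w^i)' .$$

Let $\mu_i=\int K_i$. Because $K_i'$ is odd, the integral of $K_i'(x-y)u^i(x)u^i(y)$ over a square $[-R,0]^2$ vanishes. Letting $R\to\infty$, we obtain
$$\int_{-\infty}^0(u^i-w^i)(w^i)'=\iint_{x<0<y}K_i'(x-y)\,u^i(x)u^i(y)\,dx\,dy-\frac{w^i(0)^2}2-\frac{\mu_i(1-\mu_i)}2\,u^i(-\infty)^2 .$$
In the first two terms on the right, we replace $u$ and $w$ by $\ell^*$. For the double integral, this is lemma 6.1 applied to one variable at a time. The extra factors are $O(\log L)$, and are absorbed by decreasing $c$.

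For $i=0$, those two terms then vanish. Since $u^0(-\infty)=p/2$, the result is $-\frac{p^2}{2k}(1-\frac4k)$.

For $i=1$, the last term vanishes because $\mu_1=1$. For an affine function $l(x)=l_0+l_1x$, a direct integration gives
$$\iint_{x<0<y}K_1'(x-y)\,l(x)l(y)\,dx\,dy=\frac{l_0^2}2-\frac{l_1^2}4\int x^2K_1 .$$
Here $l_1=-\kappa s/\pi$, and by (5) the result is $-\frac{s^2}{2(k-2)}$.

The half-line $x>0$ follows by reflection, with $\bar p$ in place of $p$. Altogether,
$$\sum_\sigma\int\tau\,\Sigma_\sigma w_\sigma'=-\frac{p^2+\bar p^2}k\Big(1-\frac4k\Big)-\frac{2s^2}{k-2}+O(L^{-c}).$$
Subtracting this from (18) proves the proposition. ∎

### 6.2 Proof of theorem 2.1

We have $-\int e\,dn_0=Le_\infty$. On the cylinder, equations (3) and (17) and proposition 6.2 give the stated energy.

On the strip, we remove the two fictitious roots from (17) and divide by two. This gives the stated energy with
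$$e_{\rm b}=e(0)-\int e\,dn_1 .$$

For the quasi-shift, let $g(x)=\log\frac{\cosh x+\sin\gamma}{\cosh x-\sin\gamma}$. Differentiating in $\gamma$ shows that $\int g=2\pi\gamma$. The fictitious roots cancel in (3), so lemma 6.1 gives
$$\log\mathsf B=-\int g\,d(\nu_+-\nu_-)=\int g'\,(u_+-u_-)=\frac{2\kappa s}\pi\int g+O(L^{-c})=\frac{4\pi s}{k-2}+O(L^{-c}).$$
This completes the proof. ∎

## 7 Conclusion

We have constructed the primary states of the continuous series in the staggered Temperley–Lieb model, on the cylinder and on the strip, for all $0<\beta<2$. Their energies, quasi-shifts and density agree with the black hole predictions. The errors are powers of $N$, so the result determines the finite part of the density as well as its logarithmic divergence.

The theorem is not a classification of the spectrum. We have not shown that $e_\infty$ is the ground-state energy per site, or that no other family lies below the one constructed here. For these statements the evidence remains numerical [6, 12, 14]. The Hamiltonian is not Hermitian, and our method sees only real Bethe roots. For the same reason it does not cover general descendant states, or the discrete states expected when $p<-\frac12$.

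## Appendix A. The asymptotics of the eigenvalues

We prove (10) for $\sigma=+$. The other sign follows from $(\lambda,s)\mapsto(-\lambda,-s)$.

Put $R=\lambda^\kappa$, $r=\lambda e^y$ and $\Psi=r^{1/2}\psi$. Equation (9) becomes
$$\frac{d^2\Psi}{dr^2}+\Big(1-\frac{2s}r-\frac{p^2-\frac14}{r^2}-\Big(\frac rR\Big)^{k-2}\Big)\Psi=0 .$$
We match two approximations at $r_1=R^\delta$, where $\delta=\frac{k-2}{2(k-1)}$.

**The interval $(0,r_1]$.** Without the last term, $\Psi$ is the regular Coulomb function with angular momentum $p-\frac12$ and charge $s$. The Volterra equation shows that the last term changes $(\Psi,\Psi')$ at $r_1$ by a relative amount $O(r_1^{k-1}R^{2-k})=O(R^{-c})$.

By the asymptotics of the confluent hypergeometric function [24, ch. 7], the Prüfer angle at $r_1$ is $\Theta_1+O(R^{-c})$, where
$$\Theta_1=r_1-s\log2r_1-\frac\pi2\Big(p-\frac12\Big)+\arg\Gamma\big(\tfrac12+p+is\big).$$
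This is the angle counted from $r=0$, with no additional multiple of $\pi$. To see this, deform continuously to $p=\frac12$ and $s=0$, with the last term switched off. The solution is then $\sin r$.

**The interval $[r_1,\infty)$.** With $t=r/R$, the equation is
$$\Psi_{tt}=\big(R^2F+(p^2-\tfrac14)t^{-2}\big)\Psi,\qquad F=t^{k-2}-1+\frac{2s}{Rt}.$$
For $t\ge r_1/R$, the function $F$ has a single simple zero $t_0=1+O(1/R)$.

We apply the turning-point theorem of [24, ch. 11, §3]. It approximates the decaying solution and its derivative by an Airy function. The relative error is controlled by $R^{-1}$ times the variation of the error-control function. The derivative of that function is $O(t^{-2})$ for small $t$, is bounded near $t_0$, and is $O(t^{-1-k/2})$ for large $t$. The relative error is therefore $O(1/r_1)$.

The Prüfer angle of the decaying solution at $r_1$, counted from infinity, is thus $\Theta_2+O(R^{-c})$, where
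$$\Theta_2=\frac\pi4+R\int_{r_1/R}^{t_0}\sqrt{-F}\,dt .$$
We expand the square root to first order in $2s/(Rt)$. The error is $O(r_1^{-1})$ from small $t$, and $O(R^{-1/2})$ from the turning point. We also use
$$\int_\epsilon^1\frac{dt}{t\sqrt{1-t^{k-2}}}=\log\frac1\epsilon+\frac{2\log2}{k-2}+O(\epsilon^{k-2}).$$
The result is
$$\Theta_2=\frac\pi4+IR-r_1-s\log\frac R{r_1}-\frac{2s\log2}{k-2}+O(R^{-c}).$$

**Matching.** The sum $\Theta_1+\Theta_2$ tends to infinity with $\lambda$, so there are infinitely many eigenvalues. An eigenfunction with $j-\frac12$ zeros satisfies $\Theta_1+\Theta_2=\pi(j+\frac12)+O(R^{-c})$. This reads
$$IR-s\log(2^\kappa R)+\arg\Gamma\big(\tfrac12+p+is\big)-\frac{\pi p}2=\pi j+O(R^{-c}).$$
Since $IR=\pi e^{\kappa\theta}$, this is (10).

## Appendix B. The spectral determinant

Assume that $\kappa$ is not an integer. Define $y_0$ by $e^{(k-2)y_0}=C(1+|\lambda|)^2$, with $C$ large. For $\operatorname{Re}y\ge y_0$, the function $V^{1/2}=e^{ky/2}(1+\cdots)$ expands in a convergent series of terms $\lambda^ie^{\mu y}$. An exponent $\mu=0$ could occur only if $\kappa$ were an even integer. Let $\Omega(y,\lambda)$ be the term-by-term primitive of this series. It satisfies $|\Omega(y_0)|\le C(1+|\lambda|)^\kappa$.

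The Liouville–Green theorem [24, ch. 6] gives a unique solution $\chi$ of (9) with
$$\chi\sim V^{-1/4}e^{-\Omega}\qquad\text{as }\operatorname{Re}y\to\infty,\quad|\operatorname{Im}y|\le\tfrac52\gamma .$$
It is entire in $\lambda$, and $\log(|\chi|+|\chi'|)\le C(1+|\lambda|)^\kappa$ at $y_0$.

The series for $\psi$ gives polynomial bounds at $y=-\log(1+|\lambda|)$. Between this point and $y_0$ we have $|V|^{1/2}\le C(1+|\lambda|)^\kappa$, and Gronwall's inequality bounds $\psi$ and $\psi'$ at $y_0$. It follows that the Wronskian
$$A(\lambda)=\chi\psi'-\chi'\psi$$
is an entire function of order at most $\kappa$. It is real for real $\lambda$, and its zeros are the eigenvalues. At a zero, $A'$ is a non-zero multiple of (11), so the zeros are simple. As $A(0)\neq0$, we may choose the sign so that $A(0)>0$.

Equation (9) is invariant under the substitutions $(y,\lambda)\mapsto(y\pm2i\gamma,q^{\mp2}\lambda)$. They multiply $\psi$ by $q^{\pm2p}$ and change the sign of $\Omega$. The solutions
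$$\chi_\pm(y,\lambda)=\chi(y\pm2i\gamma,q^{\mp2}\lambda)$$
therefore behave like $\mp iV^{-1/4}e^{\Omega}$ as $y\to+\infty$ along the real axis. Their growing parts cancel in the sum, so $\chi_++\chi_-$ is a multiple of $\chi$. Taking the Wronskian with $\psi$, we find that
$$q^{-2p}A(q^{-2}\lambda)+q^{2p}A(q^2\lambda)$$
vanishes whenever $A(\lambda)=0$. Such a $\lambda$ is real, so the two terms are complex conjugates. This proves (12).

## References

[1] A. Morin-Duchesne, *A proof of selection rules for critical dense polymers*, J. Phys. A 44 (2011) 495003.

[2] P. A. Pearce, J. Rasmussen, *Solvable critical dense polymers*, J. Stat. Mech. (2007) P02015.

[3] P. A. Pearce, J. Rasmussen, J.-B. Zuber, *Logarithmic minimal models*, J. Stat. Mech. (2006) P11017.

[4] R. J. Baxter, *Critical antiferromagnetic square-lattice Potts model*, Proc. R. Soc. A 383 (1982) 43.

[5] J. L. Jacobsen, H. Saleur, *The antiferromagnetic transition for the square-lattice Potts model*, Nucl. Phys. B 743 (2006) 207.

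[6] Y. Ikhlef, J. L. Jacobsen, H. Saleur, *A staggered six-vertex model with non-compact continuum limit*, Nucl. Phys. B 789 (2008) 483.

[7] Y. Ikhlef, J. L. Jacobsen, H. Saleur, *An integrable spin chain for the $SL(2,\mathbb R)/U(1)$ black hole sigma model*, Phys. Rev. Lett. 108 (2012) 081601.

[8] E. Witten, *String theory and black holes*, Phys. Rev. D 44 (1991) 314.

[9] C. Candu, Y. Ikhlef, *Nonlinear integral equations for the $SL(2,\mathbb R)/U(1)$ black hole sigma model*, J. Phys. A 46 (2013) 415401.

[10] H. Frahm, A. Seel, *The staggered six-vertex model: conformal invariance and corrections to scaling*, Nucl. Phys. B 879 (2014) 382.

[11] V. V. Bazhanov, G. A. Kotousov, S. M. Koval, S. L. Lukyanov, *On the scaling behaviour of the alternating spin chain*, JHEP 08 (2019) 087.

[12] V. V. Bazhanov, G. A. Kotousov, S. M. Koval, S. L. Lukyanov, *Scaling limit of the $\mathcal Z_2$ invariant inhomogeneous six-vertex model*, Nucl. Phys. B 965 (2021) 115337.

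[13] N. F. Robertson, J. L. Jacobsen, H. Saleur, *Lattice regularisation of a non-compact boundary conformal field theory*, JHEP 02 (2021) 180.

[14] H. Frahm, S. Gehrmann, G. A. Kotousov, *Scaling limit of the staggered six-vertex model with $U_q(\mathfrak{sl}(2))$ invariant boundary conditions*, SciPost Phys. 16 (2024) 149.

[15] K. K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, Commun. Math. Phys. 357 (2018) 1009.

[16] H. Duminil-Copin, K. K. Kozlowski, P. Lammers, I. Manolescu, *Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-\frac12$*, arXiv:2603.06268.

[17] P. Dorey, R. Tateo, *Anharmonic oscillators, the thermodynamic Bethe ansatz, and nonlinear integral equations*, J. Phys. A 32 (1999) L419.

[18] A. Avila, *Convergence of an exact quantization scheme*, Commun. Math. Phys. 249 (2004) 305.

[19] A. Klümper, M. T. Batchelor, P. A. Pearce, *Central charges of the 6- and 19-vertex models with twisted boundary conditions*, J. Phys. A 24 (1991) 3111.

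[20] V. E. Korepin, *Calculation of norms of Bethe wave functions*, Commun. Math. Phys. 86 (1982) 391.

[21] E. K. Sklyanin, *Boundary conditions for integrable quantum systems*, J. Phys. A 21 (1988) 2375.

[22] N. Kitanine, K. K. Kozlowski, J. M. Maillet, G. Niccoli, N. A. Slavnov, V. Terras, *Correlation functions of the open XXZ chain I*, J. Stat. Mech. (2007) P10009.

[23] A. Morin-Duchesne, Y. Saint-Aubin, *The Jordan structure of two dimensional loop models*, J. Stat. Mech. (2011) P04007.

[24] F. W. J. Olver, *Asymptotics and Special Functions*, Academic Press, 1974.
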